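\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ii}{^{(i)}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\tilde O}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\smax}{smax}
\DeclareMathOperator{\dist}{dist}

\title{Min-Max Resource Sharing:\\ Optimal Complexity and Multicommodity Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many block subproblems must be solved to minimize, to accuracy $\epsilon$, the congestion that $k$ convex blocks place on $m$ shared resources. Classical decomposition methods use $\tO(k/\epsilon^2)$ block solves. Chen, Graur and Sidford reduced this to $m^{o(1)}k/\epsilon$ and asked whether $\tO(k/\epsilon)$ is possible and what the optimal number is. We give a randomized method that uses $\tO(k+\sqrt{k\Theta}/\epsilon)$ block solves, where $\Theta\in[1,k]$ is the sum of the widths of the blocks. We also prove that no randomized method with black-box access to the blocks can do better, up to logarithmic factors. The subproblems may be solved \emph{inexactly}: each solve need only recover a fixed fraction of the available decrease, up to a small additive error. As a consequence, directed concurrent multicommodity flow reduces to $\tO(k+\sqrt{k\Theta}/\epsilon)$ ordinary minimum cost flow computations.

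\bigskip
\textbf{Keywords:} resource sharing, block angular structure, inexact methods, block coordinate descent, oracle complexity, multicommodity flow.

\bigskip
\textbf{AMS:} 68Q25; 68W20; 90C06; 90C25; 90C35
\end{abstract}

\section{Introduction}
Many large optimization problems consist of independent parts that interact only through shared resources. Examples include network routing, scheduling, chip design and block angular linear programming. A good solver is often available for each part, while none scales to the whole problem.

Decomposition methods exploit this by calling the solver on one part at a time. Their cost is dominated by these calls, so the basic question is how many calls are needed.

\subsection{The Problem}
We consider the problem
\begin{equation}\label{F}
\min_{x=(x^{(1)},\dots,x^{(k)})}\Big\{F(x):=\sum_{i=1}^k f_i(x\ii)+\Big\|\sum_{i=1}^k x\ii\Big\|_\infty\Big\}.
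\end{equation}
Here $x\ii\in\R^m_+$ lists the amounts of the $m$ resources used by block $i$, and the convex function $f_i$ encodes the constraints and costs of that block. The last term is the \emph{congestion}. Units are chosen so that an optimal solution has congestion at most $1$. Block $i$ uses at most $\theta_i\le1$ units of any resource, and $\Theta:=\sum_i\theta_i\le k$ is the \emph{total width}.

The function $f_i$ is accessed only through \emph{block solves}, which minimize $f_i$ plus a convex function of our choice. Given an error tolerance $\epsilon\in(0,1)$ and a confidence level $\rho\in(0,1)$, we want to find $\bar x$ with
\[
\Prob(F(\bar x)-F^*\le\epsilon)\ge1-\rho
\]
using as few block solves as possible. The notation $\tO$ and $\tilde\Omega$ hides polylogarithmic factors.

\subsection{Literature Review}
Price-directive decomposition \cite{PST,GK,Radzik} needs $\tO(k/\epsilon^2)$ block solves with linear objectives. Sampling the blocks improves this when every width is at most $\theta\ll1$: the packing-covering method of \cite{DJSW} uses $\tO(k\theta/\epsilon^2)$ solves. The exponent $2$ is inherent for methods of Dantzig--Wolfe type \cite{KY}. With quadratic subproblems a $1/\epsilon$ rate is possible, at the price of polynomial factors in the dimension \cite{BI}.

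Sherman \cite{Sherman} avoided such factors by weighting an entropy regularizer with the current resource prices (area convexity). He obtained running time $\tO(mk/\epsilon)$ for undirected multicommodity flow. The technique was developed further in \cite{BSW,JT}. For packing and covering programs given by an explicit matrix, nearly tight $1/\epsilon$ bounds were recently proved in \cite{DK}.

The closest work is that of Chen, Graur and Sidford \cite{CGS}, who call \eqref{F} composite $\ell_{1,\infty}$-regression. They solve it with $m^{o(1)}k/\epsilon$ high accuracy block solves and deduce running time $m^{1+o(1)}k/\epsilon$ for directed multicommodity flow. To our knowledge these are the best bounds to date. The factor $m^{o(1)}$ in the number of solves comes from the $\ell_{q,p}$-regression problems that keep their iterates at low congestion. They ask whether $\tO(k/\epsilon)$ single-commodity computations suffice, and they ask for the optimal query complexity.

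In a separate line of work, Tappenden, Richt\'arik and Gondzio \cite{TRG} analyzed randomized block coordinate descent with inexact updates. They allow the suboptimality of an update to have a multiplicative part $\alpha$ and an additive part $\beta$, and they absorb both into a one-step recursion for the expected residual.

\subsection{Contribution}
We apply the idea of \cite{TRG} to problem \eqref{F}. This cannot be done directly, because the congestion is neither smooth nor separable. We therefore construct a short sequence of smooth \emph{stage problems}, each of which inexact coordinate descent solves to high accuracy in $\tO(k)$ updates. Table~\ref{tab} summarizes the results.

\begin{table}[h!]\centering
\begin{tabular}{|l|l|c|}
\hline
Source & Objective of a block solve & Number of block solves\\ \hline
\cite{GK,Radzik} & linear & $\tO(k/\epsilon^2)$\\
\cite{CGS} & separable convex, high accuracy & $m^{o(1)}k/\epsilon$\\
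Theorem~\ref{thm:main} & separable convex, inexact & $\tO(k+\sqrt{k\Theta}/\epsilon)$\\
Theorem~\ref{thm:lower} & any convex function, exact & $\tilde\Omega(k+\sqrt{k\Theta}/\epsilon)$\\ \hline
\end{tabular}
\caption{Upper and lower bounds for problem \eqref{F}.}\label{tab}
\end{table}

Since $\Theta\le k$, the upper bound answers the first question of \cite{CGS}. When $\Theta\ll k$ it gains a polynomial factor, up to $\sqrt k$. The lower bound answers the second question for black-box blocks. Theorem~\ref{thm:flow} gives the consequences for flows.

Several ingredients are borrowed. The price-weighted regularizer is Sherman's \cite{Sherman}, and confining the iterates to low congestion is an idea of \cite{CGS}. Long proximal steps computed by a randomized inner loop appear in \cite{SZ2,CJST}. The damped step and its duality gap analysis follow \cite{SZ}. The lower bound adapts the hidden chains of \cite{WS}. What is new is the stage problem \eqref{Phi}, whose block condition numbers are governed by the widths, the analysis linking the stages, and a family of convex sets that hides a chain from arbitrary convex queries.

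The lower bound does not exclude faster algorithms that inspect the blocks, for instance when they are flow polytopes of a known graph. For flows with $\Theta$ of order $k$, we improve the reduction but not the bound $m^{1+o(1)}k/\epsilon$ on the total time. The constants are not optimized, and we report no experiments.

\subsection{Outline}
Section~\ref{sec:not} fixes the notation. Section~\ref{sec:alg} presents the method and analyzes one stage. The upper and lower bounds are proved in Sections~\ref{sec:up} and~\ref{sec:low}. Section~\ref{sec:prac} implements the inexact update for multicommodity flows.

\section{Assumptions and Notation}\label{sec:not}
Real arithmetic, $\exp$ and $\ln$ have unit cost. Squares and square roots of vectors are taken entrywise.

\subsection{Block structure}
Let $X_i$ be the domain of $f_i$, and put
\[
X:=X_1\times\dots\times X_k,\qquad f(x):=\sum_if_i(x\ii),\qquad L(x):=\sum_ix\ii .
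\]
We call $L(x)$ the \emph{load}.
\begin{assumption}\label{ass}
Each $f_i$ is proper, closed and convex, with $X_i\subseteq[0,\theta_i]^m$ and $1/k\le\theta_i\le1$. We have $0\le f\le W$ on $X$. Some minimizer $x^*$ of \eqref{F} satisfies $\|L(x^*)\|_\infty\le1$.
\end{assumption}
Raising the widths to $1/k$ adds at most $1$ to $\Theta$, so that condition is harmless. An unknown scale of congestion can be found by trying powers of two, as in the proof of Theorem~\ref{thm:flow}. The bound $W$ will enter only logarithmically.

\subsection{The regularizer}
Let $\ell:=1+\ln k$ and
\[
h(u):=(u+\tfrac1k)\ln(1+ku)-u,\qquad H_e(x):=\sum_ih(x\ii_e),\quad e=1,\dots,m.
\]
Then $h(0)=0$, $h'(u)=\ln(1+ku)\in[0,\ell]$ on $[0,1]$, and $h''(u)=1/(u+\frac1k)$. In particular,
\begin{equation}\label{HL}
0\le H(x)\le\ell L(x).
\end{equation}
For weights $w\in\R^m_+$ and points $u,v\in[0,1]^m$, define
\[
\dist_w(u,v)^2:=\sum_ew_e\Big(\sqrt{u_e+\tfrac1k}-\sqrt{v_e+\tfrac1k}\Big)^2 .
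\]
This distance satisfies the triangle inequality. For points of $X$ we sum the squared distances over the blocks. Applying $\ln z\le z-1$ to $z=\sqrt{b/a}$ gives
\begin{equation}\label{hell}
a\ln(a/b)-a+b\ge(\sqrt a-\sqrt b)^2,\qquad a,b>0.
\end{equation}
For $a=u+\frac1k$ and $b=v+\frac1k$, the left side equals $h(u)-h(v)-h'(v)(u-v)$.

\subsection{The soft maximum and the penalty}
We use the constants
\begin{equation}\label{par}
M:=1200\ell^2,\quad A:=\frac{2(W+2)}\epsilon,\quad \Lambda:=2\ln(2AMm),\quad \eta:=M\Lambda\sqrt{\frac k\Theta},\quad T:=\Big\lceil\frac1\epsilon\sqrt{\frac\Theta k}\Big\rceil .
\end{equation}
They satisfy $\eta\ge M\Lambda$, $\ \eta T\ge M\Lambda/\epsilon$ and $T(W+2)\le A$. For $z\in\R^m$, let
\[
\smax(z):=M\ln\sum_e\exp\Big(\frac{z_e}M\Big),\qquad B(z):=AM\ln\Big(1+\sum_e\exp\Big(\frac{z_e-2\eta}M\Big)\Big).
\]
Both functions are convex and increasing. The gradient of $\smax$ is a probability vector, and $\|\nabla B\|_1\le A$. Let $\Psi$ be either function. From $\ln(1+a)\le a$ and $\exp(a)\le1+a+a^2$ for $|a|\le1$, we get
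\begin{equation}\label{smooth}
\Psi(z+d)\le\Psi(z)+\ip{\nabla\Psi(z)}{d}+\tfrac1M\ip{\nabla\Psi(z)}{d^2}\qquad\text{if }\|d\|_\infty\le M.
\end{equation}
If $y=\nabla\smax(z)$ and $y'=\nabla\smax(z')$, then direct substitution and \eqref{hell} give
\begin{equation}\label{kl}
\smax(z')-\smax(z)=\ip{y'}{z'-z}-M\sum_ey'_e\ln\frac{y'_e}{y_e}\le\ip{y'}{z'-z}-M\|\sqrt{y'}-\sqrt y\|_2^2 .
\end{equation}

\section{The Algorithm}\label{sec:alg}
The method is stated as Algorithm~\ref{alg}, and its parts are defined below. We write $g(x):=\eta L(x)+H(x)$.

\begin{algorithm}[H]
\caption{Staged inexact coordinate descent}\label{alg}
\begin{algorithmic}[1]
\STATE Input: $x\in X$, inexactness parameters $\alpha\in[0,1)$ and $\beta\ge0$. Set $s_0=c_1=0\in\R^m$.
\FOR{$t=1,\dots,T$}
\FOR{$j=1,\dots,J$}
\STATE Choose block $i$ with probability $p_i$
\STATE Compute $u\in X_i$ satisfying \eqref{inexact}
\STATE $x\ii\leftarrow x\ii+\tau_i(u-x\ii)$
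\ENDFOR
\STATE $x_t=x$, \quad $y_t=\nabla\smax(c_t+g(x_t))$
\STATE $s_t=s_{t-1}+\eta y_t$, \quad $c_{t+1}=\eta\sum_{t'\le t}L(x_{t'})-2H(x_t)$
\ENDFOR
\STATE Output $\bar x=\frac1T\sum_{t=1}^Tx_t$
\end{algorithmic}
\end{algorithm}

\subsection{Generic description}
Stage $t$ approximately minimizes, over $X$, the function
\begin{equation}\label{Phi}
\Phi_t(x):=\eta tf(x)+\ip{s_{t-1}}{L(x)}+\smax(c_t+g(x))+B(g(x)).
\end{equation}
The vector $s_{t-1}$ accumulates past prices and $c_t$ accumulates past loads. The penalty $B$ keeps $x_t$ at constant congestion. Placing $H$ \emph{inside} the last two terms gives every block curvature in proportion to the current prices
\[
w(x):=\nabla\smax(c_t+g(x))+\nabla B(g(x))\in\R^m_+ .
\]
The block subproblem at $x$ is to minimize, in $u$,
\[
V_i(x,u):=\eta tf_i(u)+\ip{s_{t-1}+\eta w(x)}{u}+\sum_ew_e(x)h(u_e).
\]
Define the block gaps and their sum by
\[
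\gamma_i(x):=V_i(x,x\ii)-\min_uV_i(x,u),\qquad\Gamma(x):=\sum_i\gamma_i(x).
\]
By convexity of $\smax$ and $B$, we have $\Phi_t(u)-\Phi_t(x)\ge\sum_i[V_i(x,u\ii)-V_i(x,x\ii)]$ for all $u\in X$. Hence
\begin{equation}\label{gap}
\Phi_t(x)-\min\Phi_t\le\Gamma(x).
\end{equation}

\subsection{Inexact update}
Step 5 accepts any $u\in X_i$ with
\begin{equation}\label{inexact}
V_i(x,u)\le\min_vV_i(x,v)+\alpha\gamma_i(x)+\beta .
\end{equation}
This is the error model of \cite{TRG}, except that the multiplicative part refers to the gap of the chosen block. The probabilities and step sizes are
\begin{equation}\label{steps}
\kappa_i:=1+\frac{256\eta^2\theta_i}M,\qquad K:=\sum_i\kappa_i=k(1+256M\Lambda^2),\qquad p_i:=\frac{\kappa_i}K,\qquad\tau_i:=\frac{1-\alpha}{\kappa_i}.
\end{equation}
If $L(x)$ and $H(x)$ are maintained, an update costs $O(m)$ operations besides the block solve.

\begin{lemma}\label{lem:sc}
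Let $\hat u$ minimize $V_i(x,\cdot)$ and let $w=w(x)$. Then $V_i(x,u)-V_i(x,\hat u)\ge\dist_w(u,\hat u)^2$ for all $u\in X_i$. In particular, $\dist_w(x\ii,\hat u)^2\le\gamma_i(x)$.
\end{lemma}
\begin{proof}
Subtract $\sum_ew_e[h(u_e)-h(\hat u_e)-h'(\hat u_e)(u_e-\hat u_e)]$ from $V_i(x,u)$. The result is convex in $u$, and it has the same value and directional derivatives at $\hat u$ as $V_i(x,\cdot)$. It is therefore minimized at $\hat u$. Now apply \eqref{hell}.
\end{proof}

\begin{lemma}\label{lem:step}
If $x_+$ is obtained from $x$ by updating block $i$, then
\[
\Phi_t(x_+)\le\Phi_t(x)-\tau_i\big(\tfrac{1-\alpha}2\gamma_i(x)-2\beta\big).
\]
\end{lemma}
\begin{proof}
Write $\gamma=\gamma_i(x)$, $w=w(x)$ and $d=g(x_+)-g(x)$. Since $0\le h'\le\ell\le\eta$,
\[
|d_e|\le2\eta\tau_i|u_e-x\ii_e|\le2\eta\tau_i\theta_i\le M .
\]
By \eqref{smooth}, convexity of $V_i(x,\cdot)$ and \eqref{inexact},
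\begin{align*}
\Phi_t(x_+)-\Phi_t(x)&\le V_i(x,x_+\ii)-V_i(x,x\ii)+\tfrac1M\ip w{d^2}\\
&\le-\tau_i\big((1-\alpha)\gamma-\beta\big)+\tfrac1M\ip w{d^2}.
\end{align*}
Lemma~\ref{lem:sc} and \eqref{inexact} give $\dist_w(u,x\ii)^2\le2(\alpha\gamma+\beta)+2\gamma\le4\gamma+2\beta$. For $a,b\in[\frac1k,\theta_i+\frac1k]\subseteq[0,2\theta_i]$ we have $(a-b)^2\le8\theta_i(\sqrt a-\sqrt b)^2$. Thus
\[
\tfrac1M\ip w{d^2}\le\frac{64\eta^2\theta_i\tau_i^2}M(2\gamma+\beta)\overset{\eqref{steps}}\le\frac{\tau_i(1-\alpha)}4(2\gamma+\beta),
\]
and the claim follows.
\end{proof}

\subsection{Technical result}
We can now show that every stage ends with a small gap.

\begin{theorem}\label{thm:stage}
Let $\mu:=(1-\alpha)^2/(2K)$, and choose
\begin{equation}\label{Jbeta}
\beta\le\frac{\mu^2\epsilon\rho}{32T},\qquad J:=\Big\lceil\frac1\mu\ln\frac{40\eta kAT}{\mu\epsilon\rho}\Big\rceil .
\end{equation}
Then, whatever happened before stage $t$, we have $\Prob(\Gamma(x_t)>\epsilon/4)\le\rho/T$.
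\end{theorem}
\begin{proof}
Let $\xi_j$ and $\Gamma_j$ be the values of $\Phi_t(x)-\min\Phi_t$ and $\Gamma(x)$ after $j$ updates of the stage. Since $p_i\tau_i=(1-\alpha)/K$ and $K\ge k$, Lemma~\ref{lem:step} and \eqref{gap} yield
\begin{equation}\label{rec}
\E[\xi_{j+1}\mid\text{past}]\le\xi_j-\mu\Gamma_j+2\beta\le(1-\mu)\xi_j+2\beta .
\end{equation}
On $X$ we have $0\le L\le k$ and $0\le g\le2\eta k$, and $\|s_{t-1}\|_1\le\eta T$. Therefore
\[
\xi_0\le\eta T(W+k)+2\eta k(1+A)\le5\eta kA .
\]
Iterating \eqref{rec} gives $\E\xi_J\le\exp(-\mu J)\xi_0+2\beta/\mu$. Apply the first inequality in \eqref{rec} to one more, hypothetical, update. As $\xi_{J+1}\ge0$, this gives
\[
\E\Gamma_J\le\frac{\E\xi_J+2\beta}\mu\le\frac{\exp(-\mu J)\xi_0}\mu+\frac{4\beta}{\mu^2}\overset{\eqref{Jbeta}}\le\frac{\epsilon\rho}{4T}.
\]
Markov's inequality completes the proof.
\end{proof}

Two features of this result deserve comment.
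\begin{enumerate}
\item \emph{The role of $\alpha$ and $\beta$.} Inequality \eqref{rec} is a recursion of the kind studied in \cite{TRG}. The multiplicative error only affects the rate, so every $\alpha<1$ is allowed. The additive error sets an accuracy floor and must be inverse polynomial.
\item \emph{Long stages.} The number of updates per stage depends on the widths through $\eta^2\Theta$. Thin blocks therefore allow a large $\eta$, and hence few stages, at no extra cost per stage.
\end{enumerate}

\section{Complexity Analysis: Upper Bound}\label{sec:up}
In the three lemmas below we suppose that Assumption~\ref{ass} holds and that $\Gamma(x_t)\le\delta:=\epsilon/4$ at the end of every stage. Write $L_t=L(x_t)$, $H_t=H(x_t)$, $H_0=0$ and $\Delta_t=H_t-H_{t-1}$. The analysis follows the functions
\[
R_t(u):=\eta tf(u)+\ip{s_t}{L(u)}+\ip{y_t}{H(u)}+B(g(u)).
\]
All four terms are nonnegative on $X$.

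\begin{lemma}\label{lem:R}
For all $u\in X$, we have $R_t(u)\ge R_t(x_t)+\frac12\dist_{y_t}(u,x_t)^2-2\delta$.
\end{lemma}
\begin{proof}
Note that $\ip{s_t}{L(u)}+\ip{y_t}{H(u)}=\ip{s_{t-1}}{L(u)}+\ip{y_t}{g(u)}$. Convexity of $B$ then gives
\[
R_t(u)-R_t(x_t)\ge\sum_i\big[V_i(x_t,u\ii)-V_i(x_t,x_t\ii)\big].
\]
Let $w=w(x_t)$ and let $\hat u$ minimize $V_i(x_t,\cdot)$. By Lemma~\ref{lem:sc} and the triangle inequality, the $i$th term is at least
\[
\dist_w(u\ii,\hat u)^2-\gamma_i(x_t)\ge\tfrac12\dist_w(u\ii,x_t\ii)^2-2\gamma_i(x_t).
\]
Sum over $i$ and use $w\ge y_t$.
\end{proof}

\begin{lemma}\label{lem:load}
For every $t\le T$,
\begin{equation}\label{Rup}
R_t(x_t)\le\eta tF^*+\ell+1+2\delta .
\end{equation}
Moreover, $\|L_t\|_\infty\le3$, and hence $0\le H_t\le3\ell$.
\end{lemma}
\begin{proof}
By \eqref{HL}, $g(x^*)\le\eta+\ell\le\frac32\eta$. So $B(g(x^*))\le AMm\exp(-\eta/(2M))\le1$ by \eqref{par}. Since $\|s_t\|_1=\eta t$, we get $R_t(x^*)\le\eta tF^*+\ell+1$, and \eqref{Rup} follows from Lemma~\ref{lem:R}. As $F^*\le W+1$, every resource $e$ satisfies
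\[
A\eta\,(L_e(x_t)-2)\le B(g(x_t))\le R_t(x_t)\le\eta T(W+2)\le\eta A.\qedhere
\]
\end{proof}

For $t\ge2$, we measure the movement between stages by
\[
D_t:=\dist_{y_{t-1}}(x_t,x_{t-1})^2,\qquad r_t:=\|\sqrt{y_t}-\sqrt{y_{t-1}}\|_2 .
\]

\begin{lemma}\label{lem:cross}
For $2\le t\le T-1$, we have $|\ip{2y_{t+1}-y_t-y_{t-1}}{\Delta_t}|\le\frac12D_t+\frac M2(r_t^2+r_{t+1}^2)$.
\end{lemma}
\begin{proof}
Fix $e$, and let $a_i$ and $b_i$ be the $e$th entries of $x_t\ii$ and $x_{t-1}\ii$, each increased by $1/k$. By Lemma~\ref{lem:load}, $\sum_ia_i\le4$ and $\sum_ib_i\le4$. The Cauchy--Schwarz inequality gives
\[
(\Delta_t)_e^2\le\ell^2\Big(\sum_i|a_i-b_i|\Big)^2\le16\ell^2\sum_i(\sqrt{a_i}-\sqrt{b_i})^2 .
\]
Thus $\ip{y_{t-1}}{\Delta_t^2}\le16\ell^2D_t$. Also $\|\Delta_t\|_\infty\le3\ell$.

Let $q=r_t+r_{t+1}$ and $y\in\{y_t,y_{t+1}\}$, and put $v=\sqrt y-\sqrt{y_{t-1}}$. Then $\|v\|_2\le q$ and $y-y_{t-1}=2v\sqrt{y_{t-1}}+v^2$ entrywise, so
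\[
|\ip{y-y_{t-1}}{\Delta_t}|\le8\ell q\sqrt{D_t}+3\ell q^2 .
\]
Since $2y_{t+1}-y_t-y_{t-1}=2(y_{t+1}-y_{t-1})-(y_t-y_{t-1})$, the quantity in the lemma is at most
\[
24\ell q\sqrt{D_t}+9\ell q^2\le\tfrac12D_t+297\ell^2q^2\le\tfrac12D_t+594\ell^2(r_t^2+r_{t+1}^2).\qedhere
\]
\end{proof}

We are ready for the main result.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold, and run Algorithm~\ref{alg} with the parameters \eqref{par}, \eqref{steps} and \eqref{Jbeta}. Then $\Prob(F(\bar x)-F^*\le\epsilon)\ge1-\rho$. For any fixed $\alpha<1$, the number of block solves is
\[
TJ=O\Big(\Big(k+\frac{\sqrt{k\Theta}}\epsilon\Big)\ln^5\frac{2mk(W+1)}{\epsilon\rho}\Big).
\]
\end{theorem}
\begin{proof}
The count follows from $T\le1+\sqrt{\Theta/k}/\epsilon$ and $K=O(k\ell^2\Lambda^2)$. By Theorem~\ref{thm:stage}, with probability at least $1-\rho$ every stage ends with gap at most $\delta$. We work on this event. Put
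\[
a_t:=R_t(x_t)-\ip{y_t}{H_t},\qquad z_t:=c_t+g(x_t)=\eta\sum_{t'\le t}L_{t'}+H_t-2H_{t-1},\qquad n_t:=\smax(z_t).
\]
Let $t\ge2$. By the definition of $R_t$, followed by Lemma~\ref{lem:R} at stage $t-1$,
\begin{align*}
a_t&=R_{t-1}(x_t)-\ip{y_{t-1}}{H_t}+\eta f(x_t)+\eta\ip{y_t}{L_t}\\
&\ge a_{t-1}-\ip{y_{t-1}}{\Delta_t}+\eta f(x_t)+\eta\ip{y_t}{L_t}+\tfrac12D_t-2\delta .
\end{align*}
Since $z_t-z_{t-1}=\eta L_t+\Delta_t-2\Delta_{t-1}$, inequality \eqref{kl} gives
\[
n_t\le n_{t-1}+\ip{y_t}{\eta L_t+\Delta_t-2\Delta_{t-1}}-Mr_t^2 .
\]
When we subtract, the terms $\eta\ip{y_t}{L_t}$ cancel. Summing over $t$ yields
\begin{equation}\label{sum}
a_T-n_T\ge a_1-n_1+\sum_{t=2}^T\big(\eta f(x_t)+\tfrac12D_t+Mr_t^2-2\delta\big)+Z,
\end{equation}
where $Z:=\sum_{t=2}^T\big(2\ip{y_t}{\Delta_{t-1}}-\ip{y_t+y_{t-1}}{\Delta_t}\big)$. If $T=1$, then $Z=0$. Otherwise we regroup the terms and apply Lemmas~\ref{lem:load} and~\ref{lem:cross}:
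\begin{align*}
Z&=2\ip{y_2}{H_1}+\sum_{t=2}^{T-1}\ip{2y_{t+1}-y_t-y_{t-1}}{\Delta_t}-\ip{y_T+y_{T-1}}{\Delta_T}\\
&\ge-\sum_{t=2}^T\big(\tfrac12D_t+Mr_t^2\big)-6\ell .
\end{align*}
For the first stage, $a_1\ge\eta f(x_1)+\eta\ip{y_1}{L_1}$ and
\[
n_1\le\ip{y_1}{z_1}+M\ln m\le\eta\ip{y_1}{L_1}+3\ell+M\ln m .
\]
Substituting into \eqref{sum} and using convexity of $f$, we find
\[
a_T-n_T\ge\eta Tf(\bar x)-9\ell-M\ln m-2\delta(T-1).
\]
On the other hand, $a_T\le R_T(x_T)$ is bounded by \eqref{Rup}, and $n_T\ge\max_e(z_T)_e\ge\eta T\|L(\bar x)\|_\infty-6\ell$. Therefore
\[
\eta T\,(F(\bar x)-F^*)\le16\ell+1+M\ln m+2\delta T\le M\ln(2m)+\tfrac12\epsilon T .
\]
Finally, $\eta T\ge M\Lambda/\epsilon$, $\ \Lambda\ge2\ln(2m)$ and $\eta\ge1$. Dividing by $\eta T$ gives $F(\bar x)-F^*\le\epsilon$.
\end{proof}

\section{Complexity Analysis: Lower Bound}\label{sec:low}
Here each $f_i$ is the indicator function of $X_i$, and the algorithm has a stronger oracle. In one call it names a block $i$ and any convex function $\varphi:\R^m\to\R$, and it receives an exact minimizer of $\varphi$ over $X_i$. The oracle may break ties arbitrarily. The algorithm must output a point of $X$.

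Clearly $k$ calls are necessary, since each $X_i$ could be a single random point of $\{0,1/k\}^m$. We now prove the other term of the bound.

\subsection{The instances}
Let $r\ge1$ be an integer, let $k$ be a multiple of $2r$, and let $\theta_i=1/r$, so that $\Theta=k/r$. Put $N:=\lceil100k/\epsilon\rceil$ and suppose that
\begin{equation}\label{S0}
S_0:=\frac1{28\epsilon\sqrt{r\ln N}}\ge4 .
\end{equation}
Let $S\ge S_0/2$ be the largest multiple of $4$ not exceeding $S_0$, and set
\[
d:=N^7,\qquad\zeta:=N^{-3},\qquad a:=(24S\ln N)^{-1/2}.
\]
Then $1/N\le a<1$ and $10rS^2\le N^2$, so $\zeta\le a/(10rS^2)$. In this section $\R^d$ carries the normalized inner product $\ip uv=\frac1d\sum_eu_ev_e$, with norm $|u|\le\|u\|_\infty$.

Divide the blocks into $k/(2r)$ \emph{groups} of $r$ \emph{pairs}. Each pair has its own independent uniform vectors $v_1,\dots,v_S\in\{-1,1\}^d$. Put $v_{S+1}=0$ and $b_j=v_{j+1}-v_j$. The two blocks of a pair are labelled by a parity $\pi\in\{0,1\}$. With $o_0=av_1$, $o_1=0$ and $I_\pi^q=\{1\le j\le\min(q,S):j\equiv\pi\bmod2\}$, define
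\[
\K_\pi^q:=\Big\{o_\pi+\sum_{j\in I_\pi^q}\lambda_jb_j+w\;:\;|\lambda_j|\le a,\ \ |w|+\zeta\sum_{j\in I_\pi^q}|\lambda_j|\le\zeta Sa\Big\}.
\]
These sets are convex and compact, and they increase with $q$. Using a direction $b_j$ shrinks the small ball in which $w$ may move. This is what makes directions that are nearly orthogonal to a query invisible to it: for every $y\in\R^d$,
\begin{equation}\label{supp}
\min_{z\in\K_\pi^q}\ip yz=\ip y{o_\pi}-\zeta Sa|y|-a\sum_{j\in I_\pi^q}\big(|\ip y{b_j}|-\zeta|y|\big)_+ .
\end{equation}

Each group has $2d$ resources of its own, so $m\le N^8$. A block uses only the resources of its group, on which
\[
X_i:=\Big\{\tfrac1{2r}(\mathbf1+z,\ \mathbf1-z)\;:\;z\in\K_\pi^S\cap[-1,1]^d\Big\}.
\]
If the blocks of a group choose the points $z_i$, the congestion of that group is
\begin{equation}\label{cong}
1+\tfrac1{2r}\Big\|\sum_iz_i\Big\|_\infty .
\end{equation}

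\begin{lemma}\label{lem:feas}
With probability at least $1-2N^{-4}$ we have $F^*=1$.
\end{lemma}
\begin{proof}
Take every $\lambda_j=a$ and $w=0$. The two points of each pair then sum to $av_{S+1}=0$. Each entry of each point is $a$ times a sum of at most $S$ independent signs. By Hoeffding's inequality, it leaves $[-1,1]$ with probability at most $2N^{-12}$. There are $kd\le N^8$ entries.
\end{proof}

\subsection{The bound}
\begin{theorem}\label{thm:lower}
Suppose that \eqref{S0} holds. Consider any randomized algorithm that makes at most
\[
\frac{\sqrt{k\Theta}}{900\,\epsilon\sqrt{\ln N}}
\]
calls. There is an instance with $F^*=1$, $\theta_i=1/r$ and $m\le N^8$, and a valid oracle, on which it fails with probability at least $0.99$ to output a point of $X$ with congestion at most $1+\epsilon$.
\end{theorem}
\begin{proof}
The number of calls is at most $kS/16$. By averaging, it suffices to fix the random bits of the algorithm and to show that, with probability at least $0.99$ over the instance, $F^*=1$ and the algorithm fails.

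\emph{A simulated run.} Suppose the $q$th call to some pair names its block $\pi$, and regard $\varphi$ as a function of $z$. Answer with a minimizer $z$ of $\varphi$ over $\K_\pi^q\cap[-1,1]^d$. The point $o_\pi$ is interior to both sets. So the function $\varphi$, restricted to the cube, has a subgradient $y$ at $z$ such that $z$ minimizes $\ip y\cdot$ over $\K_\pi^q$. Choose $(z,y)$ by a fixed rule from $\varphi$ and $\K_\pi^q$. By \eqref{supp}, if
\begin{equation}\label{valid}
|\ip y{b_j}|\le\zeta|y|\qquad\text{for all }j\in I_\pi^S\setminus I_\pi^q,
\end{equation}
then $z$ also minimizes $\ip y\cdot$ over $\K_\pi^S$, and so it is a correct answer. The real oracle returns this answer whenever it is correct.

Call a vector $v_j$ \emph{exposed} if $j=1$ or if it occurs in the definition of a set $\K_\pi^q$ used so far. Given the exposed vectors, the simulated run up to that time is determined, and the other vectors are still independent and uniform.

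Let $j\in I_\pi^S\setminus I_\pi^q$. The current call uses only indices in $I_\pi^q$, which are at most $j-2$ by parity. Earlier calls to the pair use indices at most $q-1\le j-2$. Hence $v_j$ and $v_{j+1}$ remain unexposed.

\emph{A likely event.} For fixed $y$ and a uniform sign vector $v$, Hoeffding's inequality gives
\[
\Prob\big(|\ip yv|>\tfrac12\zeta|y|\big)\le2\exp(-\zeta^2d/8)=2\exp(-N/8).
\]
Apply this bound to:
\begin{itemize}
\item each subgradient $y$ and each vector of its pair that is unexposed after that call;
\item any two distinct vectors of the instance;
\item each output $z_i$ of the simulated run and each vector that is unexposed at the end.
\end{itemize}
There are at most $3N^2$ such events, and $N\ge200$. So, with probability at least $0.99$, none of them occurs and, by Lemma~\ref{lem:feas}, $F^*=1$. In that case \eqref{valid} holds at every call, and the real run coincides with the simulated one.

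\emph{The output.} Suppose that the output is feasible. Some group received at most $rS/8$ calls. Hence a set $\mathcal P$ of at least $r/2$ of its pairs received at most $S/4$ calls each. In these pairs $v_{S/2+1}$ is unexposed.

Write each output $z_i$ of the group in the form that defines $\K_\pi^S$, and let $\bar z$ be the sum of these outputs. Each vector $v$ of the group occurs at most once in $z_i$, and $\ip v{z_i}$ differs from its coefficient by at most $2\zeta Sa$. Fix a pair in $\mathcal P$ and put $\lambda_0=a$. Then
\[
\ip{v_j}{\bar z}\ge\lambda_{j-1}-\lambda_j-4r\zeta Sa .
\]
The number $\lambda_{S/2}$ is the coefficient of the unexposed vector $v_{S/2+1}$ in one of the outputs, so $|\lambda_{S/2}|\le\zeta+2\zeta Sa$. Summing over $j$ gives
\[
\sum_{j\le S/2}\ip{v_j}{\bar z}\ge a-\zeta-2\zeta Sa-2r\zeta S^2a\ge a-5\zeta rS^2\ge\frac a2 .
\]
Let $\chi$ be the sum of the vectors $v_j$ with $j\le S/2$ over all pairs in $\mathcal P$. It has $|\mathcal P|S/2\le N$ terms whose pairwise inner products are at most $\zeta$, so $|\chi|^2\le|\mathcal P|S$. Therefore
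\[
\|\bar z\|_\infty\ge\frac{\ip\chi{\bar z}}{|\chi|}\ge\frac a2\sqrt{\frac{|\mathcal P|}S}\ge a\sqrt{\frac r{8S}} .
\]
By \eqref{cong}, the congestion exceeds $1$ by at least $1/(S\sqrt{768\,r\ln N})>\epsilon$.
\end{proof}

If \eqref{S0} fails, then $\sqrt{k\Theta}/\epsilon=O(k\sqrt{\ln N})$ and the trivial bound $k$ applies. Thus Theorem~\ref{thm:main} is optimal up to logarithmic factors throughout the range of $k$, $\Theta$ and $\epsilon$.

\section{Practical aspects of an inexact update}\label{sec:prac}
Because $\alpha$ may be a constant, a coarse model of the regularizer is enough. This lets us replace convex block solvers by linear ones.

\subsection{Piecewise linear subproblems}
Fix $x$, $i$ and $\omega>0$. For each $e$, let $\tilde h_e$ be the piecewise linear interpolant of $h$ on $[0,\theta_i]$. Its nodes are the two endpoints and all points of the interval of the form
\[
x\ii_e\pm\omega(3/2)^j\qquad\text{or}\qquad\big((3/2)^j-1\big)/k,\qquad j=0,1,2,\dots
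\]
For $\omega\le1/2$ there are $O(\ln(k/\omega))$ nodes. Let $\tilde V_i$ be $V_i$ with $h(u_e)$ replaced by $\tilde h_e(u_e)$.

\begin{lemma}\label{lem:pl}
If $(1+A)k\omega^2\le\beta/2$, then any point minimizing $\tilde V_i(x,\cdot)$ to within $\beta/2$ satisfies \eqref{inexact} with $\alpha=1/2$.
\end{lemma}
\begin{proof}
Let $u$ lie in the piece $[p,q]$, and put $P=p+\frac1k$, $U=u+\frac1k$ and $Y=x\ii_e+\frac1k$. The error $\tilde h_e(u)-h(u)$ lies between $0$ and $(q-p)^2/(8P)$. If the piece is within distance $\omega$ of $x\ii_e$, the error is at most $k\omega^2$. Otherwise $q-p\le\frac12\min\{|U-Y|,P\}$, and there are two cases.
\begin{itemize}
\item If $Y\le4U$, then $(\sqrt U+\sqrt Y)^2\le9U\le\frac{27}2P$. The error is at most $\frac{27}{64}(\sqrt U-\sqrt Y)^2$.
\item If $Y>4U$, the error is at most $P/32\le(\sqrt U-\sqrt Y)^2/32$.
\end{itemize}
Let $w=w(x)$. Since $\|w\|_1\le1+A$, we obtain
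\[
V_i(x,\cdot)\le\tilde V_i(x,\cdot)\le V_i(x,\cdot)+\tfrac12\dist_w(\cdot,x\ii)^2+\tfrac12\beta .
\]
Evaluate the upper bound at the minimizer $\hat u$ of $V_i(x,\cdot)$, where $\dist_w(\hat u,x\ii)^2\le\gamma_i(x)$ by Lemma~\ref{lem:sc}.
\end{proof}

\subsection{Multicommodity flows}
Consider a directed graph with $m$ arcs and integer capacities $\nu_e\in[1,U]$. There are $k$ commodities, each with a nonzero, routable, integer demand vector whose entries have absolute value at most $U$. The concurrent flow problem asks for flows $\phi\ii\ge0$ that meet the demands and minimize $\max_e\sum_i\phi\ii_e/\nu_e$. Let $C^*$ be the optimal value, let $\sigma_i$ be the total supply of commodity $i$, and put
\[
\Theta^*:=\sum_i\min\Big\{1,\frac{\sigma_i}{C^*\min_e\nu_e}\Big\}\in[1,k].
\]

\begin{theorem}\label{thm:flow}
Flows of congestion at most $(1+\epsilon)C^*$ can be found, with probability at least $1-\rho$, using $\tO(k+\sqrt{k\Theta^*}/\epsilon)$ minimum cost flow computations and $\tO(m)$ further operations for each. Every computation has the original vertex set, $\tO(m)$ arcs, linear costs, and integer data polynomial in $mkU/(\epsilon\rho)$.
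\end{theorem}
\begin{proof}
We have $1/(mU)\le C^*\le\sum_i\sigma_i$. Let $C$ run downwards through the powers of two, starting from the first one that is at least $\sum_i\sigma_i$. For each $C$, let $\theta_i$ be the least power of two with
\[
\theta_i\ge\max\Big\{\frac1k,\ \min\Big\{1,\frac{\sigma_i}{C\min_e\nu_e}\Big\}\Big\}.
\]
Let $f_i$ be the indicator function of the set $X_i$ of all $u\in[0,\theta_i]^m$ such that the flow $(C\nu_eu_e)_e$ meets demand $i$. One flow computation per block finds a point of $X_i$ or shows that $X_i$ is empty.

Run Algorithm~\ref{alg} with tolerance $\epsilon/2$ and $\alpha=1/2$, dividing $\rho$ among the $O(\ln(2mkU))$ possible runs. Stop as soon as some $X_i$ is empty or the output flow has congestion above $2C$. Return the best flow found.

Some optimal solution consists of acyclic flows, which satisfy $\phi\ii_e\le\sigma_i$. Hence Assumption~\ref{ass} holds whenever $C\ge C^*$. For such $C$, a successful run has congestion at most $C^*+\epsilon C/2\le2C$. The search therefore reaches a value $C\in[C^*,2C^*)$, which gives the required accuracy. It stops at the latest when $C<C^*/2$. So every run has $C\ge C^*/4$ and $\Theta=O(\Theta^*)$, and Theorem~\ref{thm:main} gives the number of block solves.

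It remains to implement a block solve. Minimizing $\tilde V_i(x,\cdot)$ is a flow problem with convex piecewise linear arc costs, and each piece can be represented by a parallel arc. All slopes and capacities are polynomially bounded, as is $1/\beta$. Measured in units of flow, round the interior nodes and the slopes to multiples of $2^{-b}$. For a suitable $b=O(\ln(2mkU/(\epsilon\rho)))$, this preserves convexity and changes the cost of every feasible flow by at most $\beta/4$. The endpoints $0$ and $C\nu_e\theta_i$ are already such multiples, so the feasible set is unchanged. Scaling by $2^b$ gives an integer instance. Its optimal solution minimizes $\tilde V_i(x,\cdot)$ to within $\beta/2$, and Lemma~\ref{lem:pl} applies.
\end{proof}

A minimum cost flow on $m$ arcs with polynomially bounded integer data can be computed exactly in time $m^{1+o(1)}$, with high probability \cite{CKL}. For polynomially bounded inputs, the total time is therefore
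\[
m^{1+o(1)}\big(k+\sqrt{k\Theta^*}/\epsilon\big).
\]
For example, with unit capacities and unit source--sink demands we have $\Theta^*\le k/C^*$, and the time is $m^{1+o(1)}k\,(1+1/(\epsilon\sqrt{C^*}))$. When $1\le C^*\le\epsilon^{-2}$, this improves the bounds of \cite{CGS} and \cite{Sherman} by a factor of $\sqrt{C^*}$, apart from the factor $m^{o(1)}$.

\end{document}
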